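\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\def\Re{\operatorname{Re}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Se}{\Sigma_{\mathrm e}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}

\title[Leading Term of the Zeta Function]{The Leading Term at Zero of the Zeta Function of a Surface with Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the Ruelle zeta function of a compact negatively curved surface with boundary and Euler characteristic $\chi<0$ vanishes at zero to order $1-\chi$ for every $C^2$ metric, without convexity or orientability. The leading coefficient is $\chi$ times the determinant of the second moment of the cohomology class of a geodesic chord. The same asymptotic holds for non-flat real analytic metrics of nonpositive curvature. It can fail for flat metrics.
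\end{abstract}
\maketitle

\section{Introduction}

Let $(\Sigma,g)$ be a compact connected Riemannian surface with curvature $K\le0$ and Euler characteristic $\chi<0$. For a conjugacy class $\gamma$ in $\pi_1(\Sigma)$, let $T_\gamma$ be the least length of a loop representing it. The Ruelle zeta function is
\[
\zeta_R(\lambda):=\prod_{\gamma}\bigl(1-e^{-\lambda T_\gamma}\bigr),\qquad \Re\lambda\gg1,
\]
where $\gamma$ runs over the nontrivial classes which are not proper powers. If $K<0$ and the boundary is empty or convex, this is the usual product over primitive closed geodesics. In general the shortest loops may run along the boundary.

For closed oriented surfaces of smooth negative curvature, $\zeta_R$ vanishes at zero to order $-\chi$. This is due to Fried \cite{Fr} in constant curvature and to Dyatlov and Zworski \cite{DZ} in general. There are versions for closed nonorientable surfaces \cite{BWS} and for generic twists \cite{HT}. For acyclic twists of contact Anosov flows, Chaubet and Dang \cite{CD} relate the leading coefficient to torsion by means of resonant states.

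Suppose from now on that $\partial\Sigma\ne\varnothing$. Hadfield \cite{Ha} proved that the order of vanishing is $1-\chi$ if $\Sigma$ is oriented, $g$ is smooth, $K<0$, and the boundary is strictly convex; for constant curvature see \cite{BJP}. He left open the value of the leading coefficient. His proof rests on the microlocal theory of open systems \cite{DG}, which requires a smooth flow with a locally maximal, uniformly hyperbolic trapped set. Poincar\'e series in this setting are treated in \cite{Ch}. We compute the coefficient, and we relax each of his four hypotheses.

Let $M$ be the unit tangent bundle, and let $\partial_-M$ be the set of inward vectors at the boundary. It carries the measure $d\mu=\cos\theta\,d\theta\,ds$, where $\theta$ is the angle with the normal. Let $t_+(z)$ be the first positive time at which the geodesic $c_z$ with initial vector $z$ meets $\partial\Sigma$. The non-escaping mass and the escape rate are
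\[
V(t):=\vol\{z\in M:t_+(z)>t\},\qquad Q:=\limsup_{t\to\infty}t^{-1}\log V(t).
\]
For $z\in\partial_-M$ with $t_+(z)<\infty$, we call $c_z|_{[0,t_+(z)]}$ a \emph{chord}. Signed intersection with it defines, up to sign, a class $[c_z]\in H^1(\Sigma;\Z)\simeq\Z^r$, where $r:=1-\chi$. Set
\begin{equation}\label{B}
B:=\frac12\int_{\partial_-M}[c_z]\,[c_z]^{\mathsf T}\,d\mu(z).
\end{equation}
The determinant of this $r\times r$ matrix does not depend on the integral basis.

\begin{theorem}\label{A}
Let $\Sigma$ be a compact connected surface, orientable or not, with nonempty boundary and $\chi<0$. Let $g$ be any $C^2$ metric of negative curvature on $\Sigma$. Then $Q<0$, the function $\zeta_R$ extends holomorphically to $\Re\lambda>Q$, the matrix $B$ is finite and positive definite, and
\[
\zeta_R(\lambda)=\chi\,\det(B)\,\lambda^{1-\chi}+O(\lambda^{2-\chi}).
\]
\end{theorem}

Uniform hyperbolicity is not needed either.

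\begin{theorem}\label{Bthm}
Let $\Sigma$ be a compact connected surface with nonempty boundary and $\chi<0$, lying in the interior of a connected real analytic Riemannian surface with $K\le0$ and $K\not\equiv0$. Then $\zeta_R$ extends holomorphically to $\Re\lambda>0$ and continuously to $\Re\lambda\ge0$, the matrix $B$ is finite and positive definite, and
\begin{equation}\label{asym}
\zeta_R(\lambda)\sim\chi\,\det(B)\,\lambda^{1-\chi},\qquad \lambda\to0,\ \Re\lambda\ge0 .
\end{equation}
\end{theorem}

Flat metrics must be excluded. For $\R^2/\Z^2$ with an open disc of radius $\varrho\in(\sqrt2/4,1/2)$ removed, we prove
\begin{equation}\label{flat}
\zeta_R(\lambda)\sim-4(1-2\varrho)^4\,\lambda^2\log^2\lambda,\qquad\lambda\to0^+ .
\end{equation}

Here is the method. Crofton's formula writes length as an integral over chords, in the spirit of \cite{Ot}. As a result, the roof function of the symbolic coding is a sum of step functions on an ordered Cantor set. In Section~\ref{s:det} we express $\zeta_R$ as a determinant built from the jumps. This adapts the kneading theory of Milnor and Thurston \cite{MT} in the weighted form of Baladi and Ruelle \cite{BR}; see also \cite{BK}. In Section~\ref{s:lead} we show that each chord contributes a matrix of rank one to the first variation at $\lambda=0$. The outcome is an analogue of the formula for the leading term of the zeta function of a graph \cite{Has,No}. It holds whenever $K\le0$ and $\int_0^\infty V\,dt<\infty$.

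It then remains to estimate $V$, which we do in Section~\ref{s:escape}. For smooth negative curvature, exponential decay is classical \cite{BoR,Yo}. The flow of a $C^2$ metric is only $C^1$, and $C^1$ horseshoes can have positive measure \cite{Bo}. We replace the usual distortion estimate by an averaging argument of the kind introduced in \cite{GLPS}. For Theorem~\ref{Bthm} we study passages near flat closed geodesics; related estimates appear in \cite{GW,LMM}.

\begin{remark}
We do not treat metrics below $C^2$, and we do not decide which smooth metrics with $K\le0$ have integrable $V$. On closed surfaces, the flat geodesics were only recently shown to form a null set \cite{RRW}.
\end{remark}

\section{Notation}

Until Section~\ref{s:escape} we assume only that $g$ is $C^2$, that $K\le0$, and that $V(t)\to0$. The positive constants $c,C$ may change from line to line.

\subsection{Geometry}

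Let $\Gamma:=\pi_1(\Sigma)$ act on the universal cover $\tilde\Sigma$, with its length metric $d$. This space is CAT(0). For smooth $g$ this follows from \cite{ABB}: a Riemannian surface with $K\le0$ and arbitrary smooth boundary is locally CAT(0). In general, choose a smooth strictly subharmonic function $\phi$. The metrics $e^{2\varepsilon\phi}g$ are negatively curved, so $g$ is a limit of smooth negatively curved metrics, and the CAT(0) inequality passes to the limit. In particular $T_\gamma=\lim d(o,\gamma^ko)/k$, where $o$ is a fixed interior point.

Santal\'o's formula \cite{Sa} gives $V(t)=\int_{\partial_-M}\max(t_+-t,0)\,d\mu$. Hence
\begin{equation}\label{moments}
\int t_+\,d\mu<\infty,\qquad\int t_+^2\,d\mu=2\int_0^\infty V\,dt,\qquad \int e^{qt_+}d\mu<\infty\quad(q<-Q).
\end{equation}
A lift of a chord $c_z$ cuts $\tilde\Sigma$ into two pieces. Let $H_z$ be one of them.

\begin{lemma}\label{crofton}
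For $p,q\in\Gamma o$,
\[
d(p,q)=\frac14\int_{\partial_-M}\sum_{\gamma\in\Gamma}|\one_{\gamma H_z}(p)-\one_{\gamma H_z}(q)|\,d\mu(z).
\]
\end{lemma}
\begin{proof}
We use Crofton's formula \cite{Sa}, a consequence of the area formula and of the invariance of Liouville measure. Since $V(t)\to0$, geodesics other than chords are negligible. The formula then says that four times the length of a rectifiable path is the integral, over lifted chords, of the number of meetings with the path. End points of chords are counted, which accounts for the part of the path on the boundary. For almost every chord the meetings are finite in number and transversal.

Apply this to the shortest path from $p$ to $q$. Two geodesics of a CAT(0) space have connected intersection. So almost every chord meets the path at most once, and does so exactly when it separates $p$ from $q$.
\end{proof}

\subsection{Topology}

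Cut $\Sigma$ into a disc along $r$ disjoint arcs avoiding the base point. Let $x_1,\dots,x_r$ be the dual free generators of $\Gamma$; the \emph{letters} are the $x_i^{\pm1}$. In this basis,
\begin{equation}\label{class}
[c_z]_i=\sum_{\gamma}\bigl(\one_{\gamma H_z}(x_io)-\one_{\gamma H_z}(o)\bigr).
\end{equation}
Let $\Omega$ be the set of infinite reduced words $\xi=\xi_1\xi_2\cdots$, with shift $\sigma$. Write $\xi^n:=\xi_1\cdots\xi_n$. The cylinder $[w]$ is the set of words beginning with $w$, and $\cF_N$ is the space of functions of the first $N$ letters.

An auxiliary hyperbolic metric with geodesic boundary identifies $\Omega$ with a Cantor set in the circle. Each element of $\Gamma$ preserves or reverses the cyclic order, and cylinders are intervals. The \emph{gaps} $F=(F^-,F^+)$ of the Cantor set correspond to the components of $\partial\tilde\Sigma$. The function $\one_{H_z}$ extends continuously to $\Omega$. There it is the indicator of an interval between the two gaps on which the lifted chord ends, or a constant if these coincide.

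The \emph{level} $|F|$ is the first position at which $F^-$ and $F^+$ differ. If $|F|\ge2$ and $x$ is their common first letter, then $\sigma F:=x^{-1}F$ is a gap of level $|F|-1$. For such $F$, let $\Delta_Ff:=f(F^+)-f(F^-)$, and let $h_F$ be the indicator of $\{\xi\in[x]:\xi\ge F^+\}$. If $e_x$ denotes the left end point of $[x]$, every locally constant function has the finite expansion
\begin{equation}\label{expand}
f=\sum_xf(e_x)\one_{[x]}+\sum_{|F|\ge2}(\Delta_Ff)\,h_F .
\end{equation}

\subsection{Dynamics}

For a chord $c_z$ and a letter $x$, set
\[
b_{z,x}(\xi):=\sum_\gamma\bigl(\one_{\gamma H_z}(xo)-\one_{\gamma H_z}(o)\bigr)\bigl(2\cdot\one_{\gamma H_z}(\xi)-1\bigr).
\]
Define the locally constant function $\tau_z(\xi):=b_{z,\xi_1}(\xi)$, the roof function $\tau:=\frac14\int\tau_z\,d\mu$, and its sums $S_n\tau:=\sum_{i<n}\tau\circ\sigma^i$.

\begin{lemma}\label{roof}
The following hold.
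\begin{enumerate}
\item $\|\tau_z\|_\infty+\sum_F|\Delta_F\tau_z|\le C(1+t_+(z))$. Hence $\sum_F|\Delta_F\tau|<\infty$, and \eqref{expand} holds for $\tau$.
\item $cn-C\le S_n\tau\le Cn$. If $\sigma^n\xi=\xi$, then $S_n\tau(\xi)=T_{\xi^n}$.
\item If $\Delta_F\tau_z\ne0$, then $|F|\le C(1+t_+(z))$, and $S_n\tau(F^+)\le t_+(z)+C$ for $n<|F|$.
\end{enumerate}
\end{lemma}
\begin{proof}
A lift contributing to $\tau_z$ meets a fixed compact set. There are at most $C(1+t_+)$ such lifts, and each contributes at most two jumps. This gives (1).

By Lemma~\ref{crofton} and dominated convergence,
\[
S_n\tau(\xi)=\lim_{k\to\infty}\bigl(d(o,\xi^ko)-d(\xi^no,\xi^ko)\bigr).
\]
If $\sigma^n\xi=\xi$ and $\gamma=\xi^n$, this is $\lim_k\bigl(d(o,\gamma^ko)-d(o,\gamma^{k-1}o)\bigr)=T_\gamma$. A path from $o$ to $\xi^ko$ must cross a lifted cutting arc at bounded distance from $\xi^no$. Thus $S_n\tau(\xi)=d(o,\xi^no)+O(1)$, and (2) follows since $d$ is comparable to the word metric.

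In (3), a contributing lift ends on the boundary component $F$, so $d(o,F)\le t_++C$. A path from $o$ to $F$ crosses the arcs just described, for $\xi=F^+$ and every $n<|F|$. This gives both claims.
\end{proof}

We postpone the proofs of the next two results to Section~\ref{s:escape}.

\begin{proposition}\label{esc1}
Under the hypotheses of Theorem~\ref{A}, $Q<0$.
\end{proposition}
\begin{proposition}\label{esc2}
Under the hypotheses of Theorem~\ref{Bthm}, $\int_0^\infty V\,dt<\infty$.
\end{proposition}

The two theorems follow from these and the following criterion, which is proved in Sections~\ref{s:det} and~\ref{s:lead}.

\begin{proposition}\label{crit}
Let $g$ be $C^2$ with $K\le0$ and $\int_0^\infty V\,dt<\infty$. Then $\zeta_R$ extends holomorphically to $\Re\lambda>Q$ and continuously to $\Re\lambda\ge0$, the matrix $B$ is finite and positive definite, and \eqref{asym} holds.
\end{proposition}

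\section{Zeta function and kneading determinant}\label{s:det}

The space $C(\Omega)$ has the approximation property. The Fredholm determinant $\det(1-\cK)$ is therefore an entire function on the space of its nuclear operators, whose norm we denote by $\|\cdot\|_1$. It is multiplicative, and it is the usual determinant for operators of finite rank \cite{Gr}.

Define
\[
\cL_\lambda f(\xi):=\sum_{\sigma\eta=\xi}e^{-\lambda\tau(\eta)}f(\eta),\qquad \cP_\lambda f:=\sum_x(\cL_\lambda f)(e_x)\one_{[x]} .
\]
Let $G$ be a gap of level at least $3$. Put $\epsilon_G=1$ if its first letter preserves the cyclic order, and $\epsilon_G=-1$ otherwise. Set
\begin{align*}
y_{G,n}(s)&:=\tau(G^-)+s\Delta_G\tau+\sum_{i=1}^{n-1}\tau\bigl((\sigma^iG)^+\bigr),\\
W_G(\lambda)&:=\sum_{n=1}^{|G|-2}\epsilon_G\cdots\epsilon_{\sigma^{n-1}G}\Bigl(\int_0^1e^{-\lambda y_{G,n}(s)}ds\Bigr)h_{\sigma^nG}.
\end{align*}
The kneading operator is
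\begin{equation}\label{K}
\cK_\lambda f:=\cP_\lambda f-\lambda\sum_{|G|\ge3}(\Delta_G\tau)\,f(G^-)\,W_G(\lambda).
\end{equation}

\begin{lemma}\label{det}
The series \eqref{K} converges in nuclear norm, locally uniformly in $\Re\lambda>0$, and $\zeta_R(\lambda)=\det(1-\cK_\lambda)$ for $\Re\lambda\gg1$. If $\int V\,dt<\infty$, the convergence is locally uniform in $\Re\lambda\ge0$ and in $\Re\lambda>Q$.
\end{lemma}
\begin{proof}
The gaps $\sigma^iG$ are distinct, so
\[
|y_{G,n}-S_n\tau(G^+)|\le\sum_F|\Delta_F\tau|\le C .
\]
By Lemma~\ref{roof}(2), the $W_G(\lambda)$ are bounded uniformly in $G$ when $\Re\lambda>0$. This gives convergence there. For $\lambda$ in a bounded subset of $\Re\lambda\ge-q$, with $q\ge0$, parts (1) and (3) give
\[
\sum_G|\Delta_G\tau|\sup_\lambda\|W_G(\lambda)\|_\infty\le C\int(1+t_+)^2e^{qt_+}d\mu .
\]
The last assertion now follows from \eqref{moments}.

To identify the determinant, first replace $\tau$ by a function in $\cF_N$, and write $\psi=e^{-\lambda\tau}$. On $\cF_N$, the operator $\cL_\lambda$ is a weighted adjacency matrix. Hence
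\begin{equation}\label{trace}
\det(1-\cL_\lambda|_{\cF_N})=\exp\Bigl(-\sum_{n\ge1}\frac1n\sum_{\sigma^n\xi=\xi}e^{-\lambda S_n\tau(\xi)}\Bigr)
\end{equation}
where the series converges absolutely. For $|F|\ge2$ we have
\[
\Delta_F(\cL_\lambda f)=\sum_{\sigma G=F}\epsilon_G\bigl(\psi(G^+)\Delta_Gf+f(G^-)\Delta_G\psi\bigr).
\]
By \eqref{expand}, it follows that
\[
\cL_\lambda f=\cN_\lambda f+\cP_\lambda f+\sum_{|G|\ge3}\epsilon_G(\Delta_G\psi)f(G^-)h_{\sigma G},
\]
where $\cN_\lambda h_G:=\epsilon_G\psi(G^+)h_{\sigma G}$ for $|G|\ge3$, and $\cN_\lambda$ annihilates $\cF_1$ and the $h_G$ of level $2$. The operator $\cN_\lambda$ is nilpotent on $\cF_N$, and $\cN_\lambda\cP_\lambda=0$. Expanding $(1-\cN_\lambda)^{-1}$, and using $\Delta_G\psi=-\lambda\Delta_G\tau\int_0^1e^{-\lambda y_{G,1}}ds$, we find $(1-\cN_\lambda)^{-1}(\cL_\lambda-\cN_\lambda)=\cK_\lambda$. That is,
\begin{equation}\label{factor}
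(1-\cN_\lambda)(1-\cK_\lambda)=1-\cL_\lambda\quad\text{on }\cF_N .
\end{equation}
Since $\cK_\lambda$ has range in $\cF_N$, its determinant $\det(1-\cK_\lambda)$ equals \eqref{trace}.

Apply this to the truncations at level $N$ of the expansion \eqref{expand} of the true $\tau$. They converge uniformly and their jumps are dominated by those of $\tau$. For large $N$ their $n$th sums are at least $cn/2-C$. So both sides pass to the limit by dominated convergence when $\Re\lambda\gg1$. Primitive periodic orbits of $\sigma$ correspond to the classes in the product defining $\zeta_R$. By Lemma~\ref{roof}(2), the limit of \eqref{trace} is $\zeta_R(\lambda)$.
\end{proof}

\section{Identification of the leading term}\label{s:lead}

\subsection{Reduction to cohomology}

The operator $\cK_0=\cP_0$ has range in $\cF_1$. On this space it acts by $(\cK_0f)(y)=\sum_xf(x)-f(y^{-1})$. Its eigenvalues there are $2r-1$ on constants, $-1$ on even functions of sum zero, and $1$ on odd functions.

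Extend $v\in\C^r\simeq H^1(\Sigma;\C)$ to letters by $v(x_i^{\pm1})=\pm v_i$, and put $f_v(\xi):=v(\xi_1)$. The eigenvalue $1$ of $\cK_0$ is semisimple, with eigenspace $E=\{f_v\}$. Let $\Pi$ be its spectral projector and $\mathcal A:=1-\cK_0+\Pi$. Then
\[
\det\mathcal A=(2-2r)2^{r-1}=2^r\chi,\qquad\Pi\mathcal A^{-1}=\mathcal A^{-1}\Pi=\Pi .
\]
Put $\cR_\lambda:=\cK_0-\cK_\lambda$. When $\|\cR_\lambda\|_1$ is small, Lemma~\ref{det} and the Neumann series give
\begin{equation}\label{schur}
\begin{split}
\zeta_R(\lambda)&=\det(\mathcal A+\cR_\lambda)\,{\det}_E\bigl(1-\Pi(\mathcal A+\cR_\lambda)^{-1}\bigr)\\
&=\bigl(2^r\chi+O(\|\cR_\lambda\|_1)\bigr)\,{\det}_E\bigl(\Pi\cR_\lambda+O(\|\cR_\lambda\|_1^2)\bigr).
\end{split}
\end{equation}
The formal derivative of $\cR_\lambda$ at zero is
\[
\cD(\tau)f:=\cP_0(\tau f)+\sum_{|G|\ge3}(\Delta_G\tau)f(G^-)W_G(0).
\]
It is linear in $\tau$, because $W_G(0)$ does not depend on $\tau$. By Lemma~\ref{roof}, $\|\cD(\tau_z)\|_1\le C(1+t_+(z))^2$. If $\int V\,dt<\infty$, dominated convergence gives
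\begin{equation}\label{first}
\cR_\lambda=\frac\lambda4\int\cD(\tau_z)\,d\mu+o(\lambda),\qquad\lambda\to0,\ \Re\lambda\ge0,
\end{equation}
in nuclear norm.

\subsection{Contribution of one chord}

\begin{lemma}\label{chord}
The matrix of $\Pi\cD(\tau_z)|_E$ is $[c_z][c_z]^{\mathsf T}$.
\end{lemma}
\begin{proof}
For $u\in\C^r$, send a flux $u(x)$ along each oriented edge of the Cayley tree labelled $x$. This flow is $\Gamma$-invariant and has no divergence. Its flux to infinity is a $\Gamma$-invariant functional $m_u$ on locally constant functions, and $m_u(\one_{[w]})=u(x)$ if $w$ ends in $x$. Checking on cylinders gives
\[
m_u(1)=0,\qquad m_u\circ\cL_0=m_u,\qquad m_u(f_v)=2\,u\cdot v .
\]
The flux leaving $H_z$ at infinity equals the flux entering it across the chord. By \eqref{class},
\begin{equation}\label{flux}
m_u(\one_{H_z})=u\cdot[c_z].
\end{equation}

Choose $N$ with $\tau_z\in\cF_N$, and use \eqref{factor} for the function $\tau_z$. At $\lambda=0$ it shows that $m_u\circ(1-\cN_0)$ annihilates $(1-\cK_0)\cF_N$, which is the kernel of $\Pi$ in $\cF_N$. As $\cN_0E=0$, we get $m_u\circ(1-\cN_0)=m_u\circ\Pi$. Differentiating \eqref{factor} at zero gives $(1-\cN_0)\cD(\tau_z)f_v=\cL_0(\tau_zf_v)$. Therefore
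\[
m_u\bigl(\Pi\cD(\tau_z)f_v\bigr)=m_u(\tau_zf_v)=\sum_xv(x)\,m_u(\one_{[x]}b_{z,x}).
\]
Now $b_{z,x^{-1}}(\xi)=-b_{z,x}(x\xi)$ and $x[x^{-1}]=\Omega\setminus[x]$. By invariance of $m_u$, the terms of $x_i$ and $x_i^{-1}$ add up to $v_i\,m_u(b_{z,x_i})$. By \eqref{class} and \eqref{flux}, this is $2v_i[c_z]_i\,(u\cdot[c_z])$. Summing over $i$ proves the lemma.
\end{proof}

\subsection{Positivity}

\begin{proof}[Proof of Proposition~\ref{crit}]
The continuation is Lemma~\ref{det}. The matrix $B$ is finite since $|[c_z]|\le C(1+t_+)$. By \eqref{schur}, \eqref{first} and Lemma~\ref{chord},
\[
\lambda^{-r}\zeta_R(\lambda)\longrightarrow2^r\chi\det(B/2)=\chi\det B .
\]

It remains to show that $u\in\R^r$ vanishes if $u\cdot[c_z]=0$ for almost every $z$. Call two gaps equivalent if $m_u$ vanishes on the interval between them. This is an equivalence relation because $m_u(1)=0$. Take a shortest path between two boundary components $F\ne F'$ of $\tilde\Sigma$. If its interior avoids the boundary, it is a chord orthogonal to both. Nearby chords then also join $F$ to $F'$, and $F,F'$ are equivalent by \eqref{flux}. Otherwise the path touches a third component $F''$, and $d(F,F'')+d(F'',F')\le d(F,F')$.

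Distances between distinct components are bounded below, so induction on the distance shows that all gaps are equivalent. Hence $u(x)=m_u(\one_{[x]})=0$ for every letter $x$.
\end{proof}

\subsection{The flat example}

We prove \eqref{flat}. Since $2\varrho>1/\sqrt2$, every line not parallel to an axis meets the disc. By compactness, long chords make a small angle $\theta$ with an axis. Such a chord crosses the corridor of width $w=1-2\varrho$ parallel to that axis exactly once. Its displacement is $w/\theta+O(1)$ along the corridor and $O(1)$ across it, and $[c_z]$ is Poincar\'e dual to the displacement, up to $O(1)$. There are four families for each axis, each with measure $\sin\theta\,d\theta$. Thus $V(t)\to0$, $\mu\{t_+>T\}=O(T^{-2})$, and the integral \eqref{B} restricted to $t_+\le T$ is $2w^2(\log T)\,\mathrm{Id}+O(1)$.

For $0<\lambda<1$ we have $\|W_G(\lambda)\|_\infty\le C/\lambda$ and $\|W_G(\lambda)-W_G(0)\|_\infty\le C\lambda|G|^2$. By Lemma~\ref{roof}, the operator $\cR_\lambda/\lambda$ differs from $\frac14\int_{t_+\le1/\lambda}\cD(\tau_z)\,d\mu$ in nuclear norm by at most
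\[
C+C\lambda\int_{t_+\le1/\lambda}(1+t_+)^3d\mu+\frac C\lambda\int_{t_+>1/\lambda}t_+\,d\mu=O(1).
\]
In particular $\|\cR_\lambda\|_1=O(\lambda|\log\lambda|)$ for small $\lambda$. Now \eqref{schur} and Lemma~\ref{chord}, with $r=2$ and $\chi=-1$, give \eqref{flat}.

\section{Escape estimates}\label{s:escape}

\subsection{Wave fronts}

In both settings we embed $\Sigma$ in a complete surface $\Se$ by attaching funnels. For Theorem~\ref{A}, first extend $g$ over a thin collar, with $K<0$, and smooth it near the outer edge. For Theorem~\ref{Bthm}, take a collar in the analytic surface. In Fermi coordinates at the outer edge the metric is $dt^2+f^2ds^2$, with $f(0,s)=1$ and $f_t(0,s)\ge-k$ for some $k>0$. Continue $K$ smoothly, keeping its sign, so that it equals a constant less than $-4k^2$ for $t\ge1/(2k)$. Solve $f_{tt}=-Kf$. Convexity gives $f\ge1/2$ and $f_t\ge-k$ up to $t=1/(2k)$, and the explicit solution stays positive afterwards.

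So $\Se$ is complete, $K\le0$, and $K$ is a negative constant outside a compact set. Distances are now measured in its universal cover, and $\varphi_t$ is its geodesic flow.

Let $J_z$ solve $J''+K(c_z(t))J=0$ with $J(0)=0$ and $J'(0)=1$. It is convex, and $R:=J'/J$ satisfies $R\ge1/t$. There is a constant $b$ with $R\le b$ for $t\ge1$. Fix $x\in\Sigma$; all constants will be independent of $x$. An interval $I$ of unit vectors at $x$, of angle $|I|$, has a \emph{front} at time $t$ of length
\[
w_I(t):=\int_IJ_z(t)\,dz .
\]

\begin{lemma}\label{hole}
For each $\delta>0$ there is an integer $T$ with the following property. If $n\ge1$ and $w_I'(n)\ge\delta$, then $I$ contains an interval $I'$ on which $t_+<n+T$, with $w_{I'}(n+T)\ge4$.
\end{lemma}
\begin{proof}
Choose $A$ so that every point of $\Se$ is within $A$ of a point at distance more than $4$ from $\Sigma$. Take $T>2A$ with $\delta(T-A)>2(A+4)e^{bA}$, and put $t_0=n+T-A$. By convexity $w_I(t_0)\ge\delta(T-A)$. From the midpoint of this front, move at most $A$ to such a point, and then follow the circle about $x$ for length $4$. On the annulus $|t-t_0|\le A$, radial projection to the circle of radius $t_0$ multiplies lengths by at most $e^{bA}$. So we have stayed in the sector of $I$. The last arc lies outside $\Sigma$ and defines $I'$.
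\end{proof}

\subsection{Proof of Proposition~\ref{esc1}}

Here $K\le-a^2<0$, so $R\ge a$. The quotient $\kappa_I:=w_I''/w_I$ is the mean of $-K$ over the front. For $I'\subset I$ and integers $m\ge1$, put
\[
q(t):=\frac{w_{I'}(t)}{w_I(t)},\qquad\beta_m:=\sup_{m\le t\le m+1}\Bigl|\int_m^t(\kappa_{I'}-\kappa_I)\Bigr| .
\]
The function $\psi=(\log q)'$ solves
\[
\psi'+(w_I'/w_I+w_{I'}'/w_{I'})\,\psi=\kappa_{I'}-\kappa_I .
\]
Solving and integrating by parts gives $|\psi(t)|\le e^{-2a(t-m)}|\psi(m)|+2\beta_m$ on $[m,m+1]$. Since $|\psi|\le b$, we obtain
\begin{equation}\label{dist}
|\log q(n-k)-\log q(n)|\le C\Bigl(1+\sum_{i=1}^k\beta_{n-i}\Bigr),\qquad 1\le k<n .
\end{equation}
Continuity of $K$ does not make the $\beta_m$ summable. The next lemma gives a power saving on average.

\begin{lemma}\label{avg}
For small $\varepsilon$ there are functions $\Phi_\varepsilon\ge0$ on the unit tangent bundle of $\Se$, with $\int\Phi_\varepsilon\,d\vol\le C\varepsilon^{1/8}$, for which the following holds. Suppose that $w_I(m+1)\le\varepsilon$, that $w_{I'}(m)\ge q\varepsilon$, and that $z\in I$ has $t_+(z)\ge m+1$. If a geodesic $\bar c$ satisfies $d(\bar c(t),c_z(t))\le\varepsilon$ on $[m,m+1]$, then
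\[
\beta_m\le\frac Cq\Bigl(\varepsilon^{1/4}+\int_m^{m+1}\Phi_\varepsilon(\bar c\,'(t))\,dt\Bigr).
\]
\end{lemma}
\begin{proof}
Put $L=\varepsilon^{3/4}$ and cover a neighbourhood of $\Sigma$ by finitely many charts. In each, extend $K$ to a bounded function of compact support on $\R^2$. For $p,y\in\R^2$, let $e$ be a Euclidean unit normal to $y$, and set
\[
A(p,y):=\int_0^1K(p+sy)\,ds,\qquad\Psi(p,y):=\frac1\varepsilon\int_{|h|\le C\varepsilon}|A(p+he,y)-A(p,y)|\,dh .
\]
The difference in the last integral is a Fourier multiplier applied to $K$. For $|y|\asymp L$, its symbol is bounded by $C\min(1,\varepsilon|\xi|)\min(1,|\xi\cdot y|^{-1})$. The mean square of this over the direction of $y$ is at most
\[
C\min(1,\varepsilon|\xi|)^2/(L|\xi|)\le C\varepsilon/L .
\]
Let $\Phi_\varepsilon(p,v)$ be the sum of $L^{-1}\int_L^{2L}\Psi(p,\ell v)\,d\ell$ over the charts containing $p$. Under $y=\ell v$, the measure $d\vol\,d\ell/L$ is comparable to $dp\,dy/L^2$. Plancherel and Cauchy--Schwarz give $\int\Phi_\varepsilon\le C(\varepsilon/L)^{1/2}=C\varepsilon^{1/8}$.

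Fix $t\in[m,m+1]$ and $\ell\in[L,2L]$, and write $\bar c\,'(t)=(p,v)$ in a chart. By the geodesic equation, $(p,v)$ is within $C\varepsilon$ of $\varphi_tz$. Since $R\le b$, it is within $C\varepsilon$ of all of $\varphi_tI$. Consider the region swept by the front of $I'$ during $[t,t+\ell]$. Parametrised by time and initial arc length, it is an embedded rectangle, and the parametrisation is within $O(L^2)$ of an affine map. By degree theory, the region therefore differs from a rectangle
\[
\{p+s\ell v+he:0\le s\le1,\ h\in H\},\qquad H\subset[-C\varepsilon,C\varepsilon],\quad|H|\ge cq\varepsilon,
\]
by a set of area $O(L^3+\varepsilon^2)$. The relative error is $O(\varepsilon^{1/4}/q)$. The area density and the length of the front are constant on the region up to a factor $1+O(L)$. Hence
\[
\Bigl|\frac1\ell\int_t^{t+\ell}\kappa_{I'}+A(p,\ell v)\Bigr|\le\frac Cq\bigl(\varepsilon^{1/4}+\Psi(p,\ell v)\bigr).
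\]
The same holds for $I$. Subtract, average in $\ell$, and integrate in $t$. The ends of the interval of integration cost $O(L)$.
\end{proof}

We next show that few geodesics often meet large values of $\Phi_\varepsilon$. Choose $C_0\ge1$ so that $\tilde\Sigma$ is within $C_0$ of $\Gamma o$. Let $O$ be a ball about $o$, of radius less than $1$, which embeds in $\Se$. Let $U_\gamma$ be the set of unit vectors over $O$ whose ray meets $\gamma O$. Put
\[
p(\gamma):=\vol\,U_\gamma,\qquad\Gamma_n:=\{\gamma:|d(o,\gamma o)-n|\le2C_0\},
\]
and extend $p$ additively to subsets of $\Gamma$. The $U_\gamma$ with $\gamma\in\Gamma_n$ have bounded overlap, so $p(\Gamma_n)\le C$.

For $z$ with $t_+(z)\ge N$, choose measurably a lift and elements $\gamma_0=1,\gamma_1,\dots,\gamma_N$ with $d(c_z(i),\gamma_io)\le C_0$. The \emph{type} of an integer interval $[i,i']$ is $\gamma_i^{-1}\gamma_{i'}\in\Gamma_{i'-i}$.

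\begin{lemma}\label{indep}
Divide $[0,N]$ into integer intervals of lengths $n_i\ge1$, and let $E_i\subset\Gamma_{n_i}$. The set of $z$ with $t_+(z)\ge N$ whose $i$th interval has type in $E_i$ for each $i$ has volume at most $e^{o(N)}\prod_ie^{o(n_i)}p(E_i)$. Here $o(n)$ denotes a fixed sublinear function.
\end{lemma}
\begin{proof}
Suppose two geodesic segments have end points within $2C_0$, and the first has length $n$. Comparison with curvature $-a^2$ shows that, after a bounded time shift,
\begin{equation}\label{shadow}
\text{their distance at time $t$ is at most }Ce^{-a\min(t,n-t)} .
\end{equation}
By uniform continuity of $K$ and the Riccati equation, their final values of $J$ agree up to a factor $e^{o(n)}$ when $n$ is large. In polar coordinates, the area measure on pairs of end points is $J\,d\vol\,dt$. So if a segment of length $n$ and type $\gamma$ has final value $J$, then $1/J\le e^{o(n)}p(\gamma)$. Likewise, the vectors for which $[0,n]$ has type $\gamma$ have volume at most $e^{o(n)}/J$. Both bounds are trivial for bounded $n$.

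Finally, $J_z(n+n')\ge J_z'(n)J_{\varphi_nz}(n')\ge aJ_z(n)J_{\varphi_nz}(n')$. Thus each sequence of types $(\gamma^{(i)})$ which occurs has volume at most $e^{o(N)}\prod e^{o(n_i)}p(\gamma^{(i)})$. Sum over the sequences.
\end{proof}

Fix an integer $D\ge(b+1)/a$. Call $\gamma\in\Gamma_{2Dk}$ \emph{$k$-bad} if there is an integer $j\ge ak/2$ such that
\[
\int_0^{2Dk}\Phi_{e^{-j}}(\varphi_tz')\,dt>e^{-j/16}\quad\text{for all }z'\in U_\gamma .
\]
By Chebyshev's inequality and bounded overlap, the $k$-bad elements have $p$-mass at most $Cke^{-ak/32}$. This is at most $e^{-ak/40}$ for $k\ge k_0$, where $k_0$ will be large. A \emph{bad window} of $z$ is an integer interval in $[0,N]$ of length $2Dk$, with $k\ge k_0$, whose type is $k$-bad.

Let $\mathcal E_N$ be the set of $z$ with $t_+(z)\ge N$ for which one of the following holds:
\begin{enumerate}
\item[(i)] there are disjoint bad windows of total length at least $N/16$;
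\item[(ii)] $\int_0^N\Phi_{e^{-j}}(\varphi_tz)\,dt>e^{-j/16}$ for some $j\ge aN/(16D)$.
\end{enumerate}
Then
\begin{equation}\label{exc}
\vol\,\mathcal E_N\le Ce^{-cN}.
\end{equation}
For (ii) this is Chebyshev's inequality. In (i), a family of windows has at most $N/k_0$ end points. Write $o(n)\le\eta n+C_\eta$. By Lemma~\ref{indep}, each family accounts for a volume at most
\[
\exp\bigl(2\eta N+C_\eta(N/k_0+2)-aN/(1280D)\bigr).
\]
The number of families is at most $\sum_{i\le N/k_0}\binom{N+1}{i}$. Taking $\eta$ small and then $k_0$ large proves \eqref{exc}.

\begin{proof}[Proof of Proposition~\ref{esc1}]
Take $T$ from Lemma~\ref{hole} with $\delta=a$; it does not depend on $k_0$. For $n=T,2T,\dots$ choose successively finer partitions $\mathcal I_n$ of the circle at $x$ into intervals with $1\le w_I(n)\le2$. By that lemma, each $I\in\mathcal I_{n-T}$ contains some $I^\dagger\in\mathcal I_n$ on which $t_+<n$.

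Let $N$ be large and $z\notin\mathcal E_N$, with $t_+(z)\ge N$. Let $n\in[N/4,3N/4]$ be a multiple of $T$ lying in no bad window, and let $z\in I\in\mathcal I_{n-T}$. We claim that
\begin{equation}\label{share}
|I^\dagger|\ge q_0|I|
\end{equation}
for a constant $q_0>0$.

Apply \eqref{dist} with $I'=I^\dagger$. We have $q(n)\ge c$ and $e^{-bk}\le w_I(n-k)\le Ce^{-ak}$. Continuity of $K$ gives $\beta_{n-k}\to0$ uniformly as $k\to\infty$, so $q(n-k)\ge e^{-o(k)}$. For $k\ge k_0$ put $m=n-k$, and choose $j$ with $e^{-j-1}<w_I(m+1)\le e^{-j}$. Then $ak/2\le j\le bk$.

If $k\le N/(8D)$, the interval $[m-Dk,m+Dk]$ lies in $[0,N]$ and contains $n$, so its type $\gamma$ is not $k$-bad. Some $z'\in U_\gamma$ therefore has $\Phi_{e^{-j}}$-integral at most $e^{-j/16}$. By \eqref{shadow} and the choice of $D$, a translate $\bar c$ of its geodesic, shifted in time, is within $e^{-j}$ of $c_z$ on $[m,m+1]$. If $k>N/(8D)$, take $\bar c=c_z$ and use the failure of (ii). In both cases Lemma~\ref{avg} gives $\beta_{n-k}\le e^{o(k)-ak/32}$. This is summable, so $q(1)\ge c$. As $J_z(1)\asymp1$, the claim follows.

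Fewer than $N/(4T)$ multiples of $T$ lie in bad windows. Indeed, a window of length $\ell\ge T$ contains at most $2\ell/T$ of them, so otherwise a minimal subcover would have total length at least $N/8$. It splits into two disjoint families, and (i) would hold. Thus \eqref{share} holds for at least $N/(5T)$ values of $n$.

For $z$ uniform on the circle, let $I_n$ be the element of $\mathcal I_n$ containing it. Successive conditioning shows that
\[
\prod_{n\le N-T}\frac{\one_{\{z\notin I_n^\dagger\}}}{1-|I_n^\dagger|/|I_n|}
\]
has mean $1$. So the directions outside $\mathcal E_N$ with $t_+\ge N$ have probability at most $(1-q_0)^{N/(5T)}$. Integrate in $x$ and add \eqref{exc}.
\end{proof}

\subsection{Proof of Proposition~\ref{esc2}}

Let $\Sigma_1$ be a compact neighbourhood of $\Sigma$ near which the metric of $\Se$ is analytic. The set $\{K=0\}\cap\Sigma_1$ has finite length. Hence every geodesic ray inside it is closed, and there are finitely many such \emph{flat geodesics}.

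In Fermi coordinates along a lift of one of them, the metric is $dy^2+f(s,y)^2ds^2$, with $f=1$ and $f_y=0$ on $y=0$, and
\[
f_{yy}/f=-K=\alpha(s)y^m+O(|y|^{m+1}).
\]
Here $m\ge2$ is even, and $\alpha\ge0$ is periodic with mean $\bar\alpha>0$. Geodesics satisfy $y''=(1-y'^2)f_y/f$. Near each of the corresponding periodic orbits of $\varphi_t$, define
\[
\rho:=(y^{m+2}+y'^2)^{1/(m+2)},\qquad\nu:=\rho^{m/2}.
\]
There $|\rho'|\le C\nu\rho$. Extend $\rho$ and $\nu$ to continuous functions which are positive off these orbits. Then $|\nabla K|\le C\nu^2/\rho$ over $\Sigma_1$. We call $\eta(t):=\int_0^t\nu$ the \emph{natural time} along a geodesic.

\begin{lemma}\label{neutral}
There are $c,\eta_0,\rho_0>0$ such that the following hold as long as $c_z$ stays in $\Sigma_1$.
\begin{enumerate}
\item $R\ge c\nu$.
\item If $\rho\le\rho_0$ at some time, then $J/\rho$ at least doubles over the next $\eta_0$ units of natural time.
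\end{enumerate}
\end{lemma}
\begin{proof}
At a time $t_*$ where $\rho=\rho_*$ is small and $\nu=\nu_*$, rescale by $Y(t)=y(t_*+t/\nu_*)/\rho_*$. On bounded intervals of natural time, $Y$ and $Y'$ are bounded, and $\alpha(s)$ tends weakly to $\bar\alpha$ as $\rho_*\to0$. Along subsequences, geodesics and Jacobi fields with bounded initial data therefore converge in $C^1$ to solutions of
\begin{equation}\label{model}
Y''=\frac{\bar\alpha}{m+1}Y^{m+1},\qquad J''=\bar\alpha Y^mJ .
\end{equation}
Define $\rho,\nu,\eta$ for this system by the same formulas. Consider a solution with $\rho>0$, and with $J>0$ and $J'\ge0$ initially. By comparison, the worst case for all the bounds below is $J'=0$ initially.

Since $Y\not\equiv0$, scaling and compactness give $R\ge c\nu$ after one unit of natural time. This proves (1) for small $\rho$, unless the geodesic started less than one unit ago. In that case $R\ge1/t\ge c\nu$. If instead $\rho$ is bounded below, then by compactness either $t$ is bounded, or the integral of $|K|$ over a preceding interval of fixed length is bounded below. Either way $R\ge c$. This proves (1).

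For (2), the quantity $E=Y'^2-2\bar\alpha Y^{m+2}/((m+1)(m+2))$ is conserved by \eqref{model}. Put $u=YY'$ and $e=|E|^{(m+4)/(2m+4)}$. By homogeneity,
\[
\frac{du}{d\eta}\asymp\rho^{2+m/2}\asymp|u|+e .
\]
Up to constant factors, $\rho$ thus decays exponentially in $\eta$ while $u<0$, and grows exponentially once $u\ge0$. In the first phase $J/\rho$ grows exponentially, because $J$ is nondecreasing.

After one unit of the second phase we have $u\asymp|u|+e$, and so $|Y'|\asymp\rho^{1+m/2}$. Also $R\ge c\nu\ge c(\log|Y'|)'$. Since $|Y'|$ solves the Jacobi equation, from then on $J$ grows at least as fast as $|Y'|$, up to a constant factor. So $J/\rho$ grows at least as fast as $\rho^{m/2}$.

Altogether, $J/\rho$ is multiplied by at least $ce^{c\eta}$ in natural time $\eta$. Choose $\eta_0$ making this factor at least $3$. The convergence to \eqref{model} gives (2) for small $\rho_0$.
\end{proof}

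\begin{lemma}\label{bdd}
If $c_z$ stays in $\Sigma_1$ up to time $n$ and $\rho(\varphi_nz)\ge\rho_0$, then the derivative with respect to the initial angle satisfies $|\partial_z\log J_z(n)|\le CJ_z(n)$.
\end{lemma}
\begin{proof}
Starting at $t\le n$, apply Lemma~\ref{neutral}(2) repeatedly, until $\rho>\rho_0$ or less than $\eta_0$ units remain. At that moment $\rho\ge c$. Afterwards $J$ grows exponentially in $\eta$, by Lemma~\ref{neutral}(1). Hence
\[
J(t)/\rho(t)\le Ce^{-c(\eta(n)-\eta(t))}J(n).
\]
Differentiating the Riccati equation gives $|(J^2\partial_zR)'|\le|\nabla K|J^3$. Convexity gives $\int_t^nJ^{-2}\le1/(J(t)^2R(t))$. Therefore
\[
|\partial_z\log J(n)|\le\int_0^n|\partial_zR|\,dt\le\int_0^n\frac{|\nabla K|}RJ\,dt\le C\int_0^{\eta(n)}\frac J\rho\,d\eta\le CJ(n).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{esc2}]
We bound the mean of $t_+$ over the circle at $x$. Take $\rho_0$ small, and then $\delta$ small. For integers $n\ge1$ choose successively finer partitions $\mathcal I_n$ into intervals with $\delta\le w_I(n)\le2\delta$. Call $I\in\mathcal I_n$ \emph{free} if $n=1$, or if it contains some $z$ with $t_+(z)\ge n$ and $\rho(\varphi_nz)\ge2\rho_0$. In the latter case Lemma~\ref{bdd} applies throughout $I$. So on every free interval, $R(n)\ge c$ and $J(n)$ is constant up to a bounded factor.

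By Lemma~\ref{hole} there are $T_0$ and $q_0>0$ such that $t_+<n+T_0$ on a proportion at least $q_0$ of each free $I\in\mathcal I_n$.

Now let $T\ge1$ be an integer. Consider the $z\in I$ with $t_+(z)\ge n+T_0+2T$ which belong to no free interval at the times in $[n+T_0,n+T_0+2T]$. During these times, each follows closely one of boundedly many oriented lifts of flat geodesics. The function $|y|$ is convex, so it is nondecreasing in one time direction from the middle time. In that direction, once $|y|\ge y_0$, the derivative of $|y|$ gains at least $cy_0^{m+1}$ in each period of $\alpha$, because $f_y$ is nondecreasing in $y$. Thus $|y|$ reaches $2y_0$ within time $Cy_0^{-m/2}$. Summing over doublings gives $|y|\le CT^{-2/m}$ at the middle time.

At that time the circle about $x$ crosses the lift almost orthogonally. By convexity of the distance to $x$, it does so only once in the given direction. So the part of the front under consideration has length at most $CT^{-2/m}$, where $m$ now denotes the largest exponent occurring. Since time $n$, each $J_z$ has grown by a factor at least $1+cT$. These $z$ therefore form a proportion at most $CT^{-1-2/m}$ of $I$, and this is summable in $T$. If there is no flat geodesic, there are no such $z$.

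For $z$ uniform on the circle, put $n_1=1$, and let $n_{i+1}$ be the first time from $n_i+T_0$ on at which $z$ lies in a free interval. If there is none, put $n_{i+1}=\infty$. Let $m_i$ be the probability that $t_+\ge n_i+T_0$, and $p_i$ the probability that $n_i<\infty$. The interval furnished by the proof of Lemma~\ref{hole} is made to leave $\Sigma$; applying that proof to $\Sigma_1$ instead, we may assume that it leaves $\Sigma_1$. For small $\delta$ it then meets no later free interval. Conditioning on the free interval at time $n_i$ gives $m_i,p_{i+1}\le(1-q_0)p_i$. By the previous paragraph, the conditional mean of the positive part of $\min(n_{i+1},t_+)-n_i$ is at most $C$. Hence the mean of $t_+$ is at most $1+C\sum_ip_i\le1+C/q_0$. Integrating in $x$ gives $\int_0^\infty V\,dt=\int_Mt_+\,d\vol<\infty$.
\end{proof}

\end{document}
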